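\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Jb}{\overline{J}}
\newcommand{\gb}{\overline{\gamma}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\conv}{conv}

\title[The leading term of the homogenization error]{The leading term of the error in periodic homogenization of convex Hamilton--Jacobi equations with a slow variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

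\begin{document}

\begin{abstract}
We identify the leading term of the homogenization error for $u^\e_t+H(x/\e,Du^\e)=V(x)$, where $H$ is any continuous, convex, coercive periodic Hamiltonian. For $C^2$ convex data we prove that $u^\e=u+\e^{2/3}w+o(\e^{2/3})$ at every point. The coefficient $w$ is an integral, along an optimal curve, of the value of a second cell problem, which is an optimal switching problem on the Aubry set. No assumption is made on the Aubry set or on the regularity of the effective Hamiltonian. We also show that the loss of the rate $O(\e)$ is typical in dimensions $n\geq3$. For an open and dense set of smooth periodic potentials, the effective Hamiltonian of classical mechanics has a corner, $w$ is positive for suitable smooth data, and the rate $O(\sqrt\e)$ of Han and Jang is attained at fixed times for suitable Lipschitz data.
\end{abstract}

\maketitle

\section{Introduction}

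Let $\T^n=\R^n/\Z^n$, and let $H=H(y,p):\T^n\times\R^n\to\R$ be continuous, and convex and coercive in $p$. Given a slowly varying potential $V$ and $\e>0$, consider the viscosity solution of
\begin{equation}\label{eq:eps}
\left\{\begin{aligned}
u^\e_t+H\left(\frac x\e,Du^\e\right)&=V(x)&&\text{in }\R^n\times(0,\infty),\\
u^\e(x,0)&=g(x)&&\text{on }\R^n.
\end{aligned}\right.
\end{equation}
By \cite{LPV}, $u^\e$ converges locally uniformly, as $\e\to0$, to the solution of
\begin{equation}\label{eq:eff}
\left\{\begin{aligned}
u_t+\Hb(Du)&=V(x)&&\text{in }\R^n\times(0,\infty),\\
u(x,0)&=g(x)&&\text{on }\R^n,
\end{aligned}\right.
\end{equation}
where $\Hb$ is the effective Hamiltonian. The formal two-scale expansion predicts an error of order $\e$, and this is correct when $V$ is constant \cite{TY}. In the presence of a slow variable, Han and Jang \cite{HJ} proved the bound $O(\sqrt\e)$.

In this paper we compute the error itself. For smooth convex data it begins with a term of order $\e^{2/3}$, which the two-scale expansion misses, and we give a formula for that term. We then show that for a generic mechanical Hamiltonian in dimension $n\geq3$, this term does occur and the bound of \cite{HJ} is optimal.

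\subsection{Relevant literature}

Capuzzo-Dolcetta and Ishii \cite{CDI} obtained the rate $O(\e^{1/3})$ without convexity. For convex Hamiltonians with no slow variable, Mitake, Tran and Yu \cite{MTY} related the rate to weak KAM theory. Tran and Yu \cite{TY} then proved the optimal bound $O(\e)$ by an argument of Burago \cite{Bu}. With a slow variable, Tu \cite{Tu} proved $O(\e)$ for a class of one-dimensional Hamiltonians.

The closest work to ours is \cite{HJ}. It gives $|u^\e-u|\leq Ct\sqrt\e$ for $t\geq\sqrt\e$, for convex Hamiltonians $H(x,y,p)$ that are Lipschitz in $x$. The examples there match this bound at times of order $\sqrt\e$, but at a fixed time they give only an error of order $\e$. The bound was recently extended to the Wasserstein space in \cite{DEHZ}, where its optimality is left open. Higher order expansions are known for viscous equations with convex initial data \cite{KL}. There the correctors depend smoothly on the momentum, whereas for first order equations they need not admit even a continuous selection \cite{MTY}.

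The dynamical notions that we use come from Mather \cite{Mat} and Ma\~n\'e \cite{Man}; see \cite{FS} for continuous Hamiltonians. Corners of $\Hb$ are known in special examples, such as Hedlund's metrics \cite{He,Ba} and the mechanical system of Zhang \cite{Zh}. The latter paper records a question of Ma\~n\'e: is $\Hb$ of class $C^1$ for a generic Lagrangian? For smooth mechanical Hamiltonians with $n=2$, the level sets of $\Hb$ above its minimum are always $C^1$ \cite{Ca}.

The exponent $2/3$ comes from a sawtooth competition that is familiar from the work of M\"uller \cite{Mu} and of Alberti and M\"uller \cite{AM} on microstructure. We borrow the device of averaging over a sliding window from \cite{AM}. An expansion governed by a further ergodic problem also appears in the theory of small transaction costs \cite{ST}. In those problems the penalty that creates the intermediate scale is part of the model. Here it has to be extracted from the dynamics of $H$.

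\subsection{Settings}

We assume the following, for some constant $C_0$.

(H1) $H\in C(\T^n\times\R^n)$ is convex in $p$, and $C_0^{-1}|p|^2-C_0\leq H(y,p)\leq C_0|p|^2+C_0$.

(H2) $V$ and $g$ are locally Lipschitz and bounded below by $-C_0(1+|x|)$.

For bounded Lipschitz data, any convex coercive $H$ can be changed for large $|p|$ so that (H1) holds and the solutions stay the same (see \cite{HJ}). Let $L$ and $\Lb$ be the Legendre transforms of $H$ and $\Hb$. We understand $u^\e(x,t)$ and $u(x,t)$ as the minima of
\[
J^\e(\gamma)=g(\gamma(0))+\int_0^t\left(L\left(\frac\gamma\e,\dot\gamma\right)+V(\gamma)\right)ds,
\qquad
\Jb(\gamma)=g(\gamma(0))+\int_0^t\left(\Lb(\dot\gamma)+V(\gamma)\right)ds
\]
over absolutely continuous curves with $\gamma(t)=x$. For $(x,t)$ in a bounded set, the minimizers stay in a fixed ball. Hence $V$ and $g$ may be multiplied by a cutoff function whenever this is convenient.

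We use the following standard facts \cite{E,Tr,HJ}. Minimizers exist, and their speeds are bounded independently of $\e$. Uniform limits of minimizers of $J^\e$ minimize $\Jb$. The least value of $\int_0^TL(\xi,\dot\xi)$ among curves from $0$ to $Tv$ is $T\Lb(v)+o(T)$. The cell problem $H(y,p+D\chi_p)=\Hb(p)$ has a periodic solution whose $W^{1,\infty}$ norm is locally bounded in $p$, and along every curve
\begin{equation}\label{eq:sub}
\frac d{ds}\chi_p(\xi)\leq L(\xi,\dot\xi)-p\cdot\dot\xi+\Hb(p)\qquad\text{a.e.}
\end{equation}
Finally, if $V,g\in C^1$, the first variation at a minimizer $\gb$ of $\Jb$ gives
\begin{equation}\label{eq:mom}
\dot{\gb}(s)\in\partial\Hb(p(s))\ \text{ for a.e. }s,\qquad\text{where}\quad p(s):=Dg(\gb(0))+\int_0^sDV(\gb(r))\,dr.
\end{equation}

\subsection{Main results and proof strategies}

For a curve $\xi$ on a compact interval, put
\[
A_p(\xi)=\int\left(L(\xi,\dot\xi)-p\cdot\dot\xi+\Hb(p)\right)ds.
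\]
The Ma\~n\'e potential $d_p(y,y')$ is the infimum of $A_p$ over all curves, of any duration, that join $y$ to $y'$ in $\T^n$. It satisfies the triangle inequality and
\[
\chi_p(y')-\chi_p(y)\leq d_p(y,y')\leq C|y-y'|.
\]
So $d_p$ is bounded and Lipschitz, locally uniformly in $p$, and closed curves have $A_p\geq0$. As a function of $p$ it is upper semicontinuous.

\begin{definition}\label{def}
Let $p\in\R^n$ and $v\in\partial\Hb(p)$. Let $Q\geq0$ be a symmetric matrix, and write $|z|_Q^2=Qz\cdot z$.

A curve $\xi:[0,\infty)\to\R^n$ is a \emph{static ray} if $A_p(\xi|_{[0,T]})+d_p(\xi(T),\xi(0))=0$ for all $T$. A \emph{phase} at $p$ is a pair $(y,\omega)\in\T^n\times\R^n$ such that some static ray starts at $y$ and satisfies $\xi(T)/T\to\omega$.

An \emph{itinerary} of duration $T$ consists of phases $(y_i,\omega_i)_{i=1}^N$, a partition of $[0,T]$ into $N$ consecutive intervals of positive length (the \emph{legs}), and a continuous $z:[0,T]\to\R^n$ with $\dot z=\omega_i-v$ on the $i$-th leg. Its cost is
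\[
\cC=\Sigma+\frac12\int_0^T|z|_Q^2\,d\sigma,\qquad\Sigma=\sum_{i=1}^Nd_p(y_i,y_{i+1})\geq0,\qquad y_{N+1}:=y_1.
\]
It is a \emph{cycle} if $z(T)=z(0)$. The value of the \emph{second cell problem} is
\[
K(p,v,Q)=\inf_{\text{cycles}}\ \frac{\cC}{T}.
\]
\end{definition}

For $V,g\in C^2$ we define
\begin{equation}\label{eq:w}
w(x,t)=\inf_{\gb}\int_0^tK\left(p(s),\dot{\gb}(s),D^2V(\gb(s))^+\right)ds.
\end{equation}
Here $\gb$ runs over the minimizers for $u(x,t)$, the momentum $p(\cdot)$ is given by \eqref{eq:mom}, and $Q^+$ denotes the positive part of a symmetric matrix. We shall see that the integrand is measurable and bounded.

\begin{theorem}\label{thm:1}
Assume {\rm(H1)--(H2)}, let $V,g\in C^2(\R^n)$, and fix $(x,t)\in\R^n\times(0,\infty)$.
\begin{enumerate}
\item[(i)] There is a constant $C$ such that, as $\e\to0$,
\[
-C\e^{2/3}\leq u^\e(x,t)-u(x,t)\leq\e^{2/3}w(x,t)+o(\e^{2/3}).
\]
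\item[(ii)] If $V$ and $g$ are convex, then
\begin{equation}\label{eq:exp}
u^\e(x,t)=u(x,t)+\e^{2/3}w(x,t)+o(\e^{2/3}).
\end{equation}
It is enough that, for each minimizer $\gb$, we have $D^2V\geq0$ near $\gb([0,t])$ and $D^2g\geq0$ near $\gb(0)$.
\item[(iii)] If $V$ is convex and $g$ is arbitrary, then \eqref{eq:exp} holds for the initial datum $g(y)+b\cdot y$, for almost every $b\in\R^n$.
\end{enumerate}
\end{theorem}

When $Q>0$, we have $K(p,v,Q)=0$ exactly when the velocity $v$ can be produced within a single static class of the Aubry set (Proposition \ref{prop:zero}). Thus $w$ is the price of having to mix phases that are separated by a barrier. The second theorem says that such barriers are typical.

\begin{theorem}\label{thm:2}
Let $n\geq3$. There is an open and dense set of $W\in C^\infty(\T^n)$ for which $H(y,p)=\frac12|p|^2-W(y)$ has the following properties, for some $p,e\in\R^n$ and $c,C>0$.
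\begin{enumerate}
\item[(i)] $\Hb(p)>\min\Hb$, and $\partial\Hb(p)$ contains two nonparallel vectors. In other words, the level set of $\Hb$ has a corner at $p$.
\item[(ii)] If $g(x)=p\cdot x$ and $V(x)=|e\cdot x|$, then
\[
u^\e(0,t)-u(0,t)\geq ct\sqrt\e-C\e\qquad\text{for all }t>0,\ \e\in(0,1).
\]
\item[(iii)] If $g(x)=p\cdot x$ and $V(x)=\frac12(e\cdot x)^2$, then \eqref{eq:exp} holds with $w(x,t)>0$ whenever $|e\cdot x|<ct$.
\end{enumerate}
\end{theorem}

After a cutoff, the data in (ii) satisfy the hypotheses of \cite{HJ}. So the rate proved there is optimal at fixed times, for a generic medium. Part (i) shows that for mechanical Lagrangians with $n\geq3$, the property in Ma\~n\'e's question fails generically.

We outline the proof of Theorem \ref{thm:1}. Suppose that the effective velocity is a mixture of phases. A curve that switches between them at time intervals $\tau$ pays about $\e/\tau$ per unit time for the switches. It also strays a distance $\tau$ from $\gb$, which costs $\tau^2$. The two costs balance at $\tau=\e^{1/3}$. To compute the constant, we must know the cost of a time block of length $\tau$ up to $o(\e)$, and there are two obstacles.

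First, the momentum changes by about $\tau$ during a block, and the phases may change at a dense set of times. As in \cite{HJ} we freeze the slow variables, but the Lipschitz estimate for doing so gives an error $\tau^2\gg\e$. Lemma \ref{lem:freeze} shows that on an interval of length $h\tau$ the true error is on average $O(h^{3/2}\e)$. This is negligible even after summing over $1/h$ intervals. Once the momentum is frozen, measurable dependence of the phases on $p$ is all that we need.

Second, a static ray may approach its asymptotic velocity arbitrarily slowly. The resulting errors in position would add up, over $1/\tau$ blocks, to much more than $\tau$. We arrange for these errors to have mean zero, and then remove them with a vector balancing theorem.

For Theorem \ref{thm:2}, we move at high speed in a rational direction along which a given trigonometric polynomial averages out. An arbitrarily small perturbation then creates two channels with different velocities.

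\begin{remark}
We do not prove \eqref{eq:exp} for general nonconvex $V$, nor for the general coupled Hamiltonians $H(x,y,p)$ of \cite{HJ}. For nonconvex $V$ our result is part {\rm(i)} together with the local form of part {\rm(ii)}. No rate is claimed for the remainder in \eqref{eq:exp}.
\end{remark}

\subsection*{Organization of this paper}
Theorems \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{sec:1} and \ref{sec:2}. Section \ref{sec:ex} determines when $K$ vanishes and computes it in examples. The Appendix contains the proofs of two lemmas on phases and itineraries.

\section{Proof of Theorem \ref{thm:1}}\label{sec:1}

\subsection{Preliminaries}

We use the scales
\[
\tau=\e^{1/3},\qquad\ell=h\tau,\qquad\rho=h^{-1/2}\tau,\qquad\text{where }0<h\leq\tfrac1{81}.
\]
Note that $\ell\rho^2=\e$. The letter $R$ denotes a large multiple of $h$. Constants $C$ may depend on the data and on $(x,t)$, but not on $\e$, $h$ or $R$. The symbol $o(\cdot)$ refers to $\e\to0$ with all other parameters fixed. We often use the following fact: in finite dimensions, the mean of an integrable function lies in the convex hull of any set that contains almost all of its values.

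The first two lemmas are proved in the Appendix. For Tonelli Hamiltonians, Lemma \ref{lem:phase}(c) is contained in Mather's theory \cite{Mat}.

\begin{lemma}\label{lem:phase}
Let $p\in\R^n$.
\begin{enumerate}
\item[(a)] Static rays have bounded speed, locally uniformly in $p$. If $\xi$ is a static ray starting at $y$, then for all $a,a'\in\T^n$ and $0\leq T\leq T'$,
\[
d_p(a,\xi(T))+A_p(\xi|_{[T,T']})+d_p(\xi(T'),a')\leq d_p(a,y)+d_p(y,a').
\]
\item[(b)] Let $\xi_k:[0,T_k]\to\R^n$ satisfy $T_k\to\infty$, $A_p(\xi_k)=o(T_k)$ and $(\xi_k(T_k)-\xi_k(0))/T_k\to\omega$. Then there are phases $(y_i,\omega_i)_{i=0}^n$ with $\omega\in\conv\{\omega_i\}$ such that, along a subsequence, $y_i=\lim\xi_k(t_{k,i})$ in $\T^n$ for some times $t_{k,0}\leq\dots\leq t_{k,n}$.
\item[(c)] $\partial\Hb(p)$ is the convex hull of the velocities of the phases at $p$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:close}
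Fix $p,v,Q$ as in Definition \ref{def}. There is $C_*=C_*(p,v,Q)$ with the following property. Take finitely many itineraries of the same duration $R$, with paths $z_j$ and costs $\cC_j$. If the weights $\theta_j>0$ have sum $1$ and $\sum_j\theta_j(z_j(R)-z_j(0))=0$, then
\[
R\,K(p,v,Q)\leq\sum_j\theta_j\cC_j+C_*.
\]
\end{lemma}

By Lemma \ref{lem:phase}(c) there is always a cycle of duration $1$ with at most $n+1$ legs, so $K$ is locally bounded. The set of $(p,y,\omega)$ such that $(y,\omega)$ is a phase at $p$ is analytic, being the projection of a Borel set of tuples $(p,y,\omega,\xi)$. By the Jankov--von Neumann theorem \cite[Propositions 7.47 and 7.50]{BS}, the function $K$ is universally measurable. Moreover, a cycle with $\cC/T\leq K+h$ can be selected as a universally measurable function of $(p,v,Q)$.

We also need the following result.

\begin{lemma}[B\'ar\'any and Grinberg \cite{BG}]\label{lem:BG}
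Let $X_1,X_2,\dots$ be subsets of the unit ball of a $d$-dimensional normed space, with $0\in\conv X_j$ for all $j$. Then there are $x_j\in X_j$ such that $\|x_1+\dots+x_k\|\leq2d$ for every $k$.
\end{lemma}

Let $\gb$ be a minimizer for $u(x,t)$. Its momentum $p(\cdot)$ is of class $C^{1,1}$. Extend it to a $C^{1,1}$ function on $\R$ with $\dot p=0$ outside $[-1,t+1]$. For a curve $\gamma$, an interval $I$ and $r\in\R$, set
\begin{gather*}
\lambda_r(s)=L\left(\frac{\gamma(s)}\e,\dot\gamma(s)\right)-p(r)\cdot\dot\gamma(s)+\Hb(p(r)),\\
\cE(\gamma;I)=\int_I\lambda_s(s)\,ds,\qquad\cE_r(\gamma;I)=\int_I\lambda_r(s)\,ds.
\end{gather*}
If $\xi=\gamma(\e\,\cdot)/\e$ on $I/\e$, then $\cE_r(\gamma;I)=\e A_{p(r)}(\xi)\geq-C\e$.

Let $\gamma(t)=x$ and $z=\gamma-\gb$. By \eqref{eq:mom} we have $\Hb(p)=p\cdot\dot{\gb}-\Lb(\dot{\gb})$. Integrating $p\cdot\dot z$ by parts gives
\begin{equation}\label{eq:id}
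J^\e(\gamma)-\Jb(\gb)=\cE(\gamma;[0,t])+\int_0^t\cR_V(s)\,ds+\cR_g,
\end{equation}
where
\[
\cR_V=V(\gamma)-V(\gb)-DV(\gb)\cdot z,\qquad\cR_g=g(\gamma(0))-g(\gb(0))-Dg(\gb(0))\cdot z(0).
\]

The function $\alpha(s)=\Hb(p(s))=\max_{|\omega|\leq C}\,(p(s)\cdot\omega-\Lb(\omega))$ is Lipschitz and semiconvex. Hence $\mu=|\alpha''|$ is a measure of mass at most $C$. We put
\[
m(s)=1+\rho^{-1}\mu([s-2\rho,s+2\rho]),\qquad\text{so that}\qquad\int_{-1}^{t+1}m\,ds\leq C.
\]

\begin{lemma}\label{lem:freeze}
Let $I'$ be an interval of length $3\ell$, let $r\in I'$, and let $I\subset I'$ be an interval with $\int_I|\dot\gamma|\leq M\ell$. Then
\[
|\cE(\gamma;I)-\cE_r(\gamma;I)|\leq h^{3/2}\Big(9\,\cE_r(\gamma;I)+C_1\e\inf_{I'}m\Big),
\]
where $C_1$ depends only on $H$, $M$ and $\|p\|_{C^{1,1}}$.
\end{lemma}

\begin{proof}
Let $m_0=\inf_{I'}m$. Since $3\ell\leq\rho$, we have $\mu([r-\rho,r+\rho])\leq\rho m_0$. Write $s\in I$ as $s=r\pm\vartheta(s)\rho$, with $0\leq\vartheta\leq3h^{3/2}$. The second derivative of $r'\mapsto\lambda_{r'}(s)$ is bounded by the measure $C|\dot\gamma(s)|\,dr'+\mu$. Therefore, at time $s$,
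\begin{align*}
|\lambda_s-\lambda_r-\vartheta(\lambda_{r\pm\rho}-\lambda_r)|&\leq C\vartheta\rho^2(|\dot\gamma|+m_0),\\
|\lambda_{r+\rho}+\lambda_{r-\rho}-2\lambda_r|&\leq C\rho^2(|\dot\gamma|+m_0).
\end{align*}
The integral of $\rho^2(|\dot\gamma|+m_0)$ over $I$ is at most $C\e m_0$.

By \eqref{eq:sub}, the function $\hat\lambda_{r'}=\lambda_{r'}-\frac d{ds}\big[\e\chi_{p(r')}(\gamma/\e)\big]$ is nonnegative. The weight $\vartheta$ is monotone on each side of $r$. So, after an integration by parts, replacing $\lambda_{r'}$ by $\hat\lambda_{r'}$ in an integral against $\vartheta$ changes it by at most $Ch^{3/2}\e$. Hence
\[
|\cE-\cE_r|\leq3h^{3/2}\int_I\big(\hat\lambda_{r+\rho}+\hat\lambda_{r-\rho}+\hat\lambda_r\big)ds+Ch^{3/2}\e m_0\leq9h^{3/2}\cE_r+C_1h^{3/2}\e m_0.\qedhere
\]
\end{proof}

Note that $h^{3/2}\e=\sqrt h\,\tau^2\ell$. Suppose that $\gamma$ has bounded speed, and cut an interval $I\subset[0,t]$ into pieces of length $\ell$ and one shorter piece. The lemma then gives
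\begin{equation}\label{eq:crude}
\cE(\gamma;I)\geq-C\big(\e+h^{-1}\tau^2|I|+\sqrt h\,\tau^2\big).
\end{equation}

\subsection{Proof}

For a minimizer $\gb$ we abbreviate
\[
v(s)=\dot{\gb}(s),\quad Q(s)=D^2V(\gb(s))^+,\quad F(s)=\partial\Hb(p(s)),\quad K(s)=K(p(s),v(s),Q(s)).
\]
The map $s\mapsto d_{p(s)}$ is Borel from $[0,t]$ to the separable space $C(\T^n\times\T^n)$, so Lusin's theorem applies to it.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:1}(i)]
Fix a minimizer $\gb$ and fix $h$. We construct a curve $\gamma$ for which the right side of \eqref{eq:id} is at most $\tau^2\big(\int_0^tK+C\sqrt h\big)$ when $\e$ is small.

\medskip
\emph{Step 1: Choose the cycles.}
For a.e. $s$ select, measurably, a cycle for $(p(s),v(s),Q(s))$ whose cost per unit time is at most $K(s)+h$. Denote its phases by $(y_i(s),\omega_i(s))$, its duration by $T_s$, and its path, extended periodically, by $z_s$. We may assume that $z_s$ has mean zero, since this can only lower the cost.

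By Lusin's theorem there is a compact set $S\subset(0,t)$ with $|[0,t]\setminus S|\leq h^2$ on which the following are all continuous in $s$: the number of legs, their lengths, the phases, $v$, $K$ and $d_{p(s)}$.

There is a number $D\geq\sqrt n$ such that, for $s\in S$, any $y,y'\in\T^n$ are joined by a curve of duration and length at most $D$ with
\begin{equation}\label{eq:conn}
A_{p(s)}\leq d_{p(s)}(y,y')+h^2.
\end{equation}
Indeed, a nearly optimal curve for one triple $(s,y,y')$ serves all nearby triples after two short segments are added, and $S\times\T^n\times\T^n$ is compact.

Let $\overline T=\max_ST_s$ and take $R\geq(\overline T+1)/h^2$. On $[0,R]$ define
\[
\psi(\sigma)=1-\exp\big(-\min\{\sigma,R-\sigma\}/\overline T\big).
\]
Then $\psi(0)=\psi(R)=0$, $\overline T|\dot\psi|=1-\psi$, and $\int_0^R(1-\psi)\leq2\overline T$.

\medskip
\emph{Step 2: Build a curve on the intermediate scale.}
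For $s\in S$ and $\theta\in[0,1]$, put $Z_{s,\theta}(\sigma)=\psi(\sigma)z_s(\sigma+\theta T_s)$. Because $z_s$ has mean zero,
\[
\pm z_s(\sigma)=\pm\frac1{T_s}\int_0^{T_s}\big(z_s(\sigma)-z_s(\sigma\mp r)\big)dr\in\frac{T_s}2\big(F(s)-v(s)\big)\subset\overline T\big(F(s)-v(s)\big).
\]
So if $i$ is the leg that is active at $\sigma+\theta T_s$, then
\begin{equation}\label{eq:mix}
v(s)+\dot Z_{s,\theta}(\sigma)=\psi(\sigma)\omega_i(s)+(1-\psi(\sigma))\omega'\qquad\text{for some }\omega'\in F(s).
\end{equation}

Cut $[0,t]$ into blocks of length $R\tau$, the last one possibly shorter. Let $\eta_\e^2$ be the measure of $\{s\notin S:\operatorname{dist}(s,S)\leq R\tau\}$. Then $\eta_\e\to0$, since $S$ is compact. Call a block $B$ \emph{good} if $|B\setminus S|\leq\eta_\e|B|$. The other blocks have total length at most $h^2+\eta_\e$, and they include the last block. In each good block $B=[a,a+R\tau]$ fix a point $s_B\in S$, and define
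\[
\dot{\tilde z}(s)=\mathbf 1_S(s)\,\dot Z_{s,\theta}\Big(\frac{s-a}\tau\Big)\qquad(s\in B),
\]
with $\theta=\theta_B$ to be chosen. Set $\dot{\tilde z}=0$ on the other blocks, and $\tilde z(0)=0$.

We use continuity on $S$, writing $\sigma=(s-a)/\tau$. Outside a subset of $B$ of measure $o(\tau)$, we have $s\in S$, the cycles at $s$ and at $s_B$ have the same active leg, and $\dot Z_{s,\theta}(\sigma)=\dot Z_{s_B,\theta}(\sigma)+o(1)$. This holds uniformly in $B$ and $\theta$. As $Z_{s_B,\theta}$ vanishes at $0$ and at $R$, the increment of $\tilde z$ over $B$ is $o(\tau)$.

By Fubini's theorem, the mean of this increment over $\theta\in[0,1]$ is exactly zero. Lemma \ref{lem:BG} therefore provides $\theta_B$ for which all partial sums of the increments are $o(\tau)$. With this choice,
\begin{equation}\label{eq:meso}
\tilde z(a+\tau\sigma)=\tau Z_{s_B,\theta_B}(\sigma)+o(\tau)\ \text{ on good blocks},\qquad\tilde z=o(\tau)\ \text{ elsewhere}.
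\end{equation}
The curve $\tilde\gamma=\gb+\tilde z$ satisfies $\dot{\tilde\gamma}(s)\in F(s)$ for a.e. $s$. We call the cycle at $s_B$, shifted by $\theta_BT_{s_B}$, the \emph{reference cycle} of $B$.

\medskip
\emph{Step 3: Build a curve on the fine scale.}
Cut $[0,t]$ into intervals $I_j=[s_j,s_{j+1}]$, $0\leq j<N$, of length $\ell$, the last one possibly shorter. Put $T_j=|I_j|/\e$. We choose points $a_j\in\T^n$ as follows. If $s_j$ is interior to a good block, let $a_j$ be the base point $y_i(s_B)$ of the leg of the reference cycle that is active just after $s_j$. Let $a_N=x/\e$. The remaining $a_j$ are arbitrary.

Take $r\in I_j$, a phase $(y,\omega)$ at $p(r)$ with static ray $\xi$, and an integer $k\geq0$. These determine a \emph{piece}: go from $a_j$ to $\xi(kT_j)$, follow $\xi$ for time $T_j$, and then go to $a_{j+1}$. For the two connections use \eqref{eq:conn} if $r\in S$, and segments of unit speed otherwise.

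A piece has duration in $[T_j,T_j+2D]$ and length at most $CT_j+2D$. By Lemma \ref{lem:phase}(a), its cost $A_{p(r)}$ is at most $C$. If $r\in S$, the cost is at most $d_{p(r)}(a_j,y)+d_{p(r)}(y,a_{j+1})+2h^2$. Also, the Ces\`aro means in $k$ of $\xi((k+1)T_j)-\xi(kT_j)$ converge to $T_j\omega$.

Fix a large constant $C'$. Let $X_j$ be the set of $(\omega,c)\in\R^n\times\R$ with $|\omega|,|c|\leq C'$ such that some piece has cost at most $c$ and displacement within $2D+1$ of $T_j\omega$. For $r\in I_j\cap S$ in a good block, define
\[
c(r)=d_{p(r)}(a_j,y_i(r))+d_{p(r)}(y_i(r),a_{j+1})+2h^2+C(1-\psi),
\]
with $i$ and $\psi$ as in \eqref{eq:mix} at time $r$. For all other $r$ let $c(r)=C$. By \eqref{eq:mix} and Lemma \ref{lem:phase}(c), we have $(\dot{\tilde\gamma}(r),c(r))\in\conv X_j$ for a.e. $r\in I_j$. Hence the mean $(\bar\omega_j,\bar c_j)$ of this pair over $I_j$ also lies in $\conv X_j$.

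Lemma \ref{lem:BG}, applied in $\R^{n+1}$, now gives $(\omega^j,c^j)\in X_j$ such that
\begin{equation}\label{eq:round}
\Big|\sum_{j\leq k}|I_j|(\omega^j-\bar\omega_j)\Big|\leq C\ell,\qquad\Big|\sum_{j\leq k}(c^j-\bar c_j)\Big|\leq C\qquad\text{for all }k.
\end{equation}
Concatenate the corresponding pieces, and rescale space and time by $\e$ so that the curve ends at $x$ at time $t$. This gives a curve $\gamma$ on $[-\delta,t]$ with $0\leq\delta\leq2D\e N$. Since $D\e N=o(\ell)$, each piece occupies a time interval within $o(\ell)$ of $I_j$. From \eqref{eq:round} and $\tilde z(t)=o(\tau)$ we get
\begin{equation}\label{eq:track}
|\gamma-\tilde\gamma|\leq Ch\tau\qquad\text{on }[0,t].
\end{equation}

\medskip
\emph{Step 4: Estimate the cost.}
Apply Lemma \ref{lem:freeze} to each piece, with its own $r$ and with $I'=[s_j-\ell,s_j+2\ell]$. Apply it once more to discard $[-\delta,0]$. With \eqref{eq:round}, this yields
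\[
\cE(\gamma;[0,t])\leq\e\sum_j\bar c_j+C\sqrt h\,\tau^2+C\e.
\]
The blocks that are not good contribute at most $C\e h^2/\ell=Ch\tau^2$ to the first term.

Now let $B$ be good, and let its reference cycle have duration $T$ and switching cost $\Sigma$. In $c(r)$ we may replace $d_{p(r)}$ and $y_i(r)$ by their counterparts for the reference cycle, which changes each $\bar c_j$ by $o(1)$. Suppose that $I_j$ is neither the first nor the last interval of $B$. By the triangle inequality, the two $d$-terms then add up to at most the cost of the switches that the reference cycle makes during $(s_j,s_{j+1}]$. The switches in an incomplete period cost at most $\Sigma+C$. Consequently
\[
\sum_{I_j\subset B}\bar c_j\leq\Big(\frac RT+1\Big)\Sigma+2hR+\frac{C\overline T}h+C.
\]
By \eqref{eq:meso}, \eqref{eq:track}, Taylor's formula and Young's inequality,
\[
\frac1\e\int_B\cR_V\,ds\leq(1+h)\Big(\frac RT+1\Big)\frac12\int_0^T|z_{s_B}|^2_{Q(s_B)}\,d\sigma+ChR.
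\]
By the choice of $R$, the two right sides add up to at most $R(K(s_B)+Ch)$. Outside the good blocks we have $\cR_V\leq Ch^2\tau^2$, and likewise $\cR_g\leq Ch^2\tau^2$.

Since $\e R=\tau^2|B|$ and $K$ is continuous on $S$, the identity \eqref{eq:id} gives
\[
\limsup_{\e\to0}\frac{u^\e(x,t)-u(x,t)}{\tau^2}\leq\int_0^tK(s)\,ds+C\sqrt h.
\]
Let $h\to0$ and take the infimum over $\gb$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:1}(i)]
After a cutoff, $|D^2V|,|D^2g|\leq\Lambda$ for some $\Lambda>0$. Let $\gamma$ minimize $J^\e$. Replace $V$ at time $s$ by the paraboloid with Hessian $\Lambda\,\mathrm{Id}$ that touches it from above at $\gamma(s)$. Do the same for $g$ at $\gamma(0)$. This leaves $J^\e(\gamma)$ unchanged, and it turns $\Jb$ into a functional $\widetilde J\geq\Jb$.

Let $\hat\gamma$ minimize $\widetilde J$. It is bounded, because $\Jb(\hat\gamma)\leq\widetilde J(\gamma)=\Jb(\gamma)\leq C$. Its momentum satisfies $\dot p=DV(\gamma)+\Lambda(\hat\gamma-\gamma)$. So $p$ is bounded, hence so is $\dot{\hat\gamma}\in\partial\Hb(p)$, and hence $\|p\|_{C^{1,1}}\leq C$.

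The identity \eqref{eq:id} holds for the modified problem, and its remainders are nonnegative. By \eqref{eq:crude} with $h=1/81$,
\[
u^\e(x,t)\geq\widetilde J(\hat\gamma)-C\tau^2\geq u(x,t)-C\tau^2.
\]
The constant is uniform over the data $g(y)+b\cdot y$ with $b$ in a bounded set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}(ii)]
Take a sequence $\e\to0$ along which $\tau^{-2}(u^\e-u)(x,t)$ tends to its lower limit $w_*$, and along which minimizers $\gamma=\gamma^\e$ converge uniformly to a minimizer $\gb$. It suffices to show that $w_*\geq\int_0^tK(s)\,ds$. For small $\e$ we have $\cR_V,\cR_g\geq0$.

\medskip
\emph{Step 1: Localize.}
Fix $h$ and $R$, and recall that $z=\gamma-\gb$. For $0\leq s\leq t-R\tau$ let
\[
f_\e(s)=\frac1{R\e}\int_s^{s+R\tau}\Big(\lambda_r(r)+\cR_V(r)+C_1\sqrt h\,\tau^2m(r)\Big)dr,\qquad\nu_\e(s)=\frac{z(s+R\tau)-z(s)}{R\tau}.
\]
Set both equal to zero for larger $s$. Lemma \ref{lem:freeze} gives $f_\e\geq-C/h$.

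The quantity $\tau^2\int f_\e$ is the mean, over $a\in[0,R\tau]$, of the integral of the above integrand over $[a,t-R\tau+a]$. Use \eqref{eq:id}, and use \eqref{eq:crude} on the two omitted intervals. This gives $\limsup\int f_\e\leq w_*+C\sqrt h$.

The functions $\nu_\e$ are bounded, and they tend weakly to zero because $z\to0$ uniformly. Define the measurable function
\[
\kappa_R(s)=\sup_{q\in\mathbb Q^n}\ \liminf_{\e\to0}\big(f_\e(s)-q\cdot\nu_\e(s)\big)\geq-C/h.
\]
Apply Fatou's lemma to $f_\e-q(\cdot)\cdot\nu_\e$ for simple functions $q(\cdot)$, and then use monotone convergence. We obtain
\begin{equation}\label{eq:kappa}
\int_0^t\kappa_R\,ds\leq w_*+C\sqrt h.
\end{equation}

Now fix $s\in(0,t)$ at which $\gb$ is differentiable, \eqref{eq:mom} holds, and $r\mapsto d_{p(r)}$ is approximately continuous. Almost every $s$ qualifies. Let $X\subset\R^n\times\R$ be the set of finite limit points of $(\nu_\e(s),f_\e(s))$.

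In Steps 2 and 3 we fix $(\nu,f)\in X$ and a subsequence converging to it, and we pass to further subsequences freely. In particular, $(z(s+\tau\sigma)-z(s))/\tau$ converges uniformly on $[0,R]$ to a Lipschitz function $z_*$ with $z_*(R)=R\nu$.

\medskip
\emph{Step 2: Freeze the momentum and extract phases.}
Cut $[s,s+R\tau]$ into $R/h$ intervals $I_j$ of length $\ell$, and let $\xi_j$ be the curve $\gamma(\e\,\cdot)/\e$ on $I_j/\e$. By approximate continuity we can choose $r_j\in I_j$ with $d_{p(r_j)}\to d_{p(s)}$ uniformly. Lemma \ref{lem:freeze} gives
\begin{equation}\label{eq:local}
(1-9h^{3/2})\sum_jA_{p(r_j)}(\xi_j)+\frac1\e\int_s^{s+R\tau}\cR_V\,dr\leq Rf_\e(s).
\end{equation}
Every term on the left is bounded below, so each one is bounded along our subsequence. As $p(r_j)\to p(s)$, it follows that $A_{p(s)}(\xi_j)=o(\ell/\e)$.

The mean velocity of $\xi_j$ tends to $v(s)+(z_*(jh+h)-z_*(jh))/h$. By Lemma \ref{lem:phase}(b), this limit is a convex combination $\sum_i\theta_{ji}\omega_{ji}$, where the $(y_{ji},\omega_{ji})$ are phases at $p(s)$ whose base points are approached by $\xi_j$ in order.

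List all these phases in order, with legs of length $\theta_{ji}h$, and omit empty legs. This gives an itinerary of duration $R$. Its path $z^\sharp$, started at $0$, agrees with $z_*$ at the multiples of $h$, so $|z^\sharp-z_*|\leq Ch$. Cut each $\xi_j$ at the times when it approaches the $y_{ji}$. The definition of $d_{p(r_j)}$ and the triangle inequality show that the switching cost satisfies
\begin{equation}\label{eq:switch}
\Sigma\leq\liminf_{\e\to0}\sum_jA_{p(r_j)}(\xi_j)+C.
\end{equation}

\medskip
\emph{Step 3: Bound the potential term.}
Write $Q=Q(s)=D^2V(\gb(s))$ and $\zeta=DV(\gamma)-DV(\gb)$. For small $b\in\R^n$, local convexity gives $V(\gamma-b)\geq V(\gb)+DV(\gb)\cdot(z-b)$. Hence, on $[s,s+R\tau]$ and for $b=o(1)$,
\begin{equation}\label{eq:coco}
\cR_V\geq\zeta\cdot b-\tfrac12|b|_Q^2-o(1)|b|^2.
\end{equation}
Taking $b$ to be a small multiple of $\zeta$ gives $|\zeta|^2\leq C\cR_V$. By \eqref{eq:local}, $\zeta(s+\tau\,\cdot)/\tau$ is therefore bounded in $L^2(0,R)$.

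Moreover $\dot\zeta=Q\dot z+o(1)$. So $\zeta(s+\tau\sigma)/\tau$ converges uniformly to $Q(c+z_*(\sigma))+c'$ for some $c\in\R^n$ and $c'\in\ker Q$. In \eqref{eq:coco}, take $b$ to be the orthogonal projection of $\tau(c+z_*(\sigma))$ onto the range of $Q$. This gives
\[
\liminf_{\e\to0}\frac1\e\int_s^{s+R\tau}\cR_V\,dr\geq\frac12\int_0^R|c+z_*|_Q^2\,d\sigma\geq\frac{1-h}2\int_0^R|c+z^\sharp|_Q^2\,d\sigma-ChR.
\]
Combine this with \eqref{eq:local}, \eqref{eq:switch} and $9h^{3/2}\leq h$. The itinerary with path $c+z^\sharp$ has increment $R\nu$, and its cost satisfies
\begin{equation}\label{eq:itin}
(1-h)\,\cC\leq Rf+ChR+C.
\end{equation}

\medskip
\emph{Step 4: Close the itineraries.}
The set $X$ is closed, its first coordinate is bounded, and its second coordinate is bounded below. By Carath\'eodory's theorem, the convex hull of $X+(\{0\}\times[0,\infty))$ is closed. It is thus the epigraph of a lower semicontinuous convex function. By \eqref{eq:itin} and Lemma \ref{lem:close}, the value of this function at $0$ is at least
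\[
k_R=(1-h)K(s)-Ch-(C+C_*)/R.
\]
Such a function is the supremum of its affine minorants. So for each $k<k_R$ there is $q\in\mathbb Q^n$ with $f\geq k+q\cdot\nu$ on $X$. This means that $\kappa_R(s)\geq k_R$.

Let $R\to\infty$ in \eqref{eq:kappa}. Fatou's lemma gives $(1-h)\int_0^tK\,ds\leq w_*+C\sqrt h$. Finally let $h\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}(iii)]
We may restrict $b$ to a ball and cut off $g$. Then $G(y)=g(y)+\frac\Lambda2|y|^2$ is convex for some $\Lambda>0$. Let $\varphi^\e(b)$ and $U^\e(b)$ be the values of $u^\e(x,t)$ for the data $g(y)+b\cdot y$ and $G(y)+b\cdot y$, respectively. Define $\varphi$ and $U$ from $u$ in the same way. These functions are concave, and the starting point of any minimizer is a supergradient. We have
\begin{equation}\label{eq:moreau}
\varphi^\e(b)=\min_{b'}\Big(U^\e(b')+\frac{|b'-b|^2}{2\Lambda}\Big).
\end{equation}
The minimum is attained at $b'_\e=b-\Lambda y_\e$, where $y_\e$ is the starting point of a minimizer for $\varphi^\e(b)$. The same holds for $\varphi$ and $U$.

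By Alexandrov's theorem we may assume that $\varphi$ is twice differentiable at $b$. Put $\bar y=D\varphi(b)$ and $b'=b-\Lambda\bar y$. For $|\beta|=\tau$, part (i) gives
\[
y_\e\cdot\beta\geq\varphi^\e(b+\beta)-\varphi^\e(b)\geq\bar y\cdot\beta-C\tau^2.
\]
Hence $|b'_\e-b'|\leq C\tau$.

The concave function $U$ is touched from below at $b'$ by a paraboloid with Hessian $-\Lambda^{-1}\mathrm{Id}$, so $DU(b')=\bar y$. Thus the problems for $\varphi(b)$ and $U(b')$ have the same minimizers, the same momenta, and the same value $w$ in \eqref{eq:w}. On the set of such contact points $DU$ is Lipschitz, and so is the map $b'\mapsto b=b'+\Lambda DU(b')$. We may therefore exclude any null set of values of $b'$.

For $r\in\mathbb Q$ and $k\in\mathbb N$, let $Y_{r,k}$ be the closed set on which $U^\e\geq U+r\tau^2$ for all $\e<1/k$. We may assume that $U$ is twice differentiable at $b'$, and that $b'$ is a density point of every $Y_{r,k}$ that contains it. If $r<w$, then $b'\in Y_{r,k}$ for some $k$, by part (ii).

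By density, $b'_\e$ is a convex combination of points of $Y_{r,k}$ at distance $o(\tau)$ from it. Concavity of $U^\e$ and the second order expansion of $U$ at $b'$ give $U^\e(b'_\e)\geq U(b'_\e)+r\tau^2-o(\tau^2)$. By \eqref{eq:moreau}, we get $\varphi^\e(b)\geq\varphi(b)+r\tau^2-o(\tau^2)$. Let $r\uparrow w$, and use part (i) for the upper bound.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:2}

\subsection{Preliminaries}

In this section $L(y,v)=\frac12|v|^2+W(y)$. Let $S_+,S_-\subset\T^n$ be disjoint closed sets. A \emph{passage} of a curve $\xi$ is an arc that has one endpoint in each set and otherwise avoids both. Let $N(\xi)$ be the number of passages.

\begin{lemma}\label{lem:split}
Let $n\geq3$. For an open and dense set of $W\in C^\infty(\T^n)$, there are $p,e\in\R^n$, disjoint closed sets $S_\pm\subset\T^n$ and constants $c,C>0$ such that:
\begin{enumerate}
\item[(S1)] $\Hb(p)>\min\Hb$, and $r\mapsto\Hb(p+re)$ is minimal at $r=0$;
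\item[(S2)] $A_p(\xi)\geq cN(\xi)-C$ for every curve $\xi$;
\item[(S3)] if $\xi:[0,T]\to\R^n$ misses $S_+$ or misses $S_-$, then $A_p(\xi)+C|e\cdot(\xi(T)-\xi(0))|\geq cT-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: Perturb the potential.}
Adding a constant to $W$ changes nothing. So it suffices to find, arbitrarily close to a given trigonometric polynomial $W_0$ of mean zero, an open set of potentials with these properties.

Choose a unit vector $a$ of rational direction that is orthogonal to no frequency of $W_0$. Since $n\geq3$, there are $k,k'\in\Z^n\setminus\{0\}$, with $k$ primitive, such that $a,k,k'$ are mutually orthogonal. Put $a'=k'/|k'|$. Let $\phi\in C^\infty(\T;[0,1])$ equal $1$ on $[-\frac18,\frac18]$ and $0$ on $[\frac38,\frac58]$. For $\eta,\delta>0$ define
\begin{gather*}
U(y)=\eta\sin^2(2\pi k\cdot y),\qquad f(y)=32\sin^4(\pi k'\cdot y),\\
W_1=U+\delta^2\big(\phi(k\cdot y)f+2(1-\phi(k\cdot y))\big).
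\end{gather*}
We fix $\eta$ arbitrarily small, and then take $\delta$ small in terms of $\eta$ and $k$. Then $W_1$ is as small as we wish in $C^\infty$. We prove (S1)--(S3) for every
\[
W=W_0+W_1+W_2\qquad\text{with}\qquad\max|W_2|<\delta^2/100.
\]
The set $\{U\leq100\delta^2\}\subset\T^n$ consists of two thin slabs. One is $S_+$, around $\{k\cdot y=0\}$, where $\phi=1$. The other is $S_-$, around $\{k\cdot y=\frac12\}$, where $\phi=0$.

\medskip
\emph{Step 2: Average out $W_0$ and choose $p$.}
For large $P$, let $\chi$ be a trigonometric polynomial with $Pa\cdot D\chi=W_0$, so that $D\chi=O(1/P)$. Put
\[
e=a'-\frac\delta Pa,\qquad p_q=Pa+qe,\qquad E(q)=\Hb(p_q)-\frac{P^2}2\qquad(q\in\R).
\]
Write $\nu=\dot\xi-Pa$. The integrand of $A_{p_q}(\xi)$ equals $\frac d{ds}\chi(\xi)+\Gamma_q+E(q)$, where
\[
\Gamma_q=\tfrac12|\nu|^2-(qe+D\chi)\cdot\nu+W_1+W_2+q\delta.
\]
Let $\kappa=\delta^2/50$. We take $P$ so large that, in each estimate below, $W_2$ and the terms of order $1/P$ add up to at most $\kappa$.

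Recall that $A_{p_q}$ is bounded below. Test this on two long straight lines. The first has $\nu=0$ and passes through the origin, so that $W_1=0$ on it. The second has $\nu=2\delta a'$ and lies in $\{k\cdot y=\frac12\}$, so that $W_1=2\delta^2$ on it. We obtain
\[
E(q)\geq\max\{-q\delta,\ q\delta-4\delta^2\}-\kappa=\delta|q-2\delta|-2\delta^2-\kappa.
\]
Also $E(0)\leq\max_yH(y,Pa+D\chi)-P^2/2\leq\kappa$. So $E$ has a minimum point $q_*$, and
\[
|q_*|\leq4.04\,\delta,\qquad-2\delta^2-\kappa\leq E(q_*)\leq\kappa.
\]
Set $p=p_{q_*}$. Then (S1) holds when $P$ is large.

\medskip
\emph{Step 3: Prove {\rm(S3)}.}
Since $\Gamma_q-\Gamma_{q_*}=(q_*-q)\,e\cdot\dot\xi$, it is enough to show that $\int_0^T(\Gamma_q+E(q_*))\geq cT-C$ for $q=\delta$ or for $q=4\delta$.

If $\xi$ misses $S_+$, then $W_1\geq2\delta^2$ along $\xi$. Hence $\Gamma_\delta\geq\frac52\delta^2-\kappa$, and $\Gamma_\delta+E(q_*)\geq\frac12\delta^2-2\kappa>0$.

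If $\xi$ misses $S_-$, then $W_1\geq\delta^2f$ along $\xi$. Use $\frac12|\nu|^2\geq b\cdot\nu-\frac12|b|^2$ with
\[
b=8\delta\sin^2(\pi k'\cdot\xi)\,a'+4\delta(e-a')+D\chi,\qquad\tfrac12|b|^2=\delta^2f+O(1/P).
\]
This gives
\[
\Gamma_{4\delta}+E(q_*)\geq-4\delta\cos(2\pi k'\cdot\xi)\,a'\cdot\dot\xi+2\delta^2-2\kappa.
\]
The first term on the right is the derivative of a bounded function of $\xi$. So (S3) holds.

\medskip
\emph{Step 4: Prove {\rm(S2)}.}
Put $\Gamma=\Gamma_{q_*}+E(q_*)$. From $|q_*e+D\chi|\leq5\delta$ we get
\[
\tfrac14|\nu|^2+U-50\delta^2\leq\Gamma\leq|\nu|^2+U+50\delta^2.
\]
Outside the slabs, therefore,
\[
\Gamma\geq\tfrac14|\nu|^2+\tfrac12U\geq\sqrt{U/2}\;|k\cdot\dot\xi|/|k|.
\]
Hence $\int\Gamma\geq b_0$ over any passage, where $b_0>0$ depends only on $\eta$ and $k$.

Let $y,y'$ lie in the same slab. Then $y+Pa/\delta$ lies in that slab too. Since $k$ is primitive, this point is joined to $y'$ by a segment inside the slab whose displacement $z$ satisfies $|z|\leq C_k$. The curve $s\mapsto y+s(Pa+\delta z)$, $0\leq s\leq1/\delta$, joins $y$ to $y'$ within the slab. Along it $\int\Gamma\leq(C_k^2+150)\delta\leq b_0/2$, provided that $\delta$ is small.

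Closed curves have $\int\Gamma=A_p\geq0$. So every curve with both ends in the same slab has $\int\Gamma\geq-b_0/2$. A general curve $\xi$ consists of $N(\xi)$ passages, at most $N(\xi)+1$ arcs with both ends in one slab, and at most two arcs outside the slabs. Thus $\int\Gamma\geq(N(\xi)-1)b_0/2$, which is (S2).
\end{proof}

\subsection{Proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $W,p,e$ be as in Lemma \ref{lem:split}.

\medskip
\emph{Step 1: Find the corner.}
Along a static ray $A_p$ stays bounded. By (S2) the ray makes finitely many passages, so a tail of it misses $S_+$ or $S_-$. By (S3), every phase at $p$ has $|e\cdot\omega|\geq c_0$, for some $c_0>0$.

By (S1), there is $v\in\partial\Hb(p)$ with $e\cdot v=0$. Lemma \ref{lem:phase}(c) then gives $\omega_\pm\in\partial\Hb(p)$ with $\pm e\cdot\omega_\pm\geq c_0$. These two vectors are not parallel, because $0\notin\partial\Hb(p)$. This proves (i).

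\medskip
\emph{Step 2: Bound the error from below.}
Let $g(x)=p\cdot x$ and $V(x)=|e\cdot x|^\beta/\beta$, with $\beta\in\{1,2\}$. Every curve ending at $0$ has $\Jb\geq-t\Hb(p)$. Equality holds for each straight line whose velocity $v\in\partial\Hb(p)$ satisfies $e\cdot v=0$. So if $\gamma$ is a minimizer for $u^\e(0,t)$ and $\xi=\gamma(\e\,\cdot)/\e$, then
\[
\Delta:=u^\e(0,t)-u(0,t)=\e A_p(\xi)+\int_0^tV(\gamma)\,ds.
\]
Let $\hat A$ denote $A_p$ minus the increment of $\chi_p$. By \eqref{eq:sub} it is additive and nonnegative on arcs.

Put $\tau_\beta=\Lambda\e^{1/(1+\beta)}$, with $\Lambda$ a large constant, and take $\lfloor t/\tau_\beta\rfloor$ consecutive blocks of length $\tau_\beta$ in $[0,t]$. On all but at most $N(\xi)$ of them, the curve misses one of the slabs. Consider such a block. Either $\hat A\geq1$ on it, or (S3) gives
\[
|e\cdot(\gamma(s+\tau_\beta/2)-\gamma(s))|\geq c\tau_\beta
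\]
for every $s$ in its first half. In the second case, the integral of $V(\gamma)$ over the block is at least $c\tau_\beta^{1+\beta}\geq c\e$. Therefore
\[
\Delta\geq c\e\big(\lfloor t/\tau_\beta\rfloor-N(\xi)\big)-C\e.
\]
On the other hand, (S2) gives $\Delta\geq c\e N(\xi)-C\e$. Together these yield
\begin{equation}\label{eq:lb}
u^\e(0,t)-u(0,t)\geq ct\,\e^{\beta/(1+\beta)}-C\e.
\end{equation}
The case $\beta=1$ is (ii).

\medskip
\emph{Step 3: Show that $w>0$.}
Let $\beta=2$. The data are convex, so \eqref{eq:exp} holds everywhere. By \eqref{eq:lb} we have $w(0,t)\geq ct$. Testing \eqref{eq:w} with the straight minimizers of Step 2 gives
\[
K(p,v,e\otimes e)\geq c\qquad\text{for all }v\in\partial\Hb(p)\text{ with }e\cdot v=0.
\]
Now let $\gb$ be any minimizer for $u(x,t)$. By \eqref{eq:mom}, $p(s)=p+r(s)e$ with $r(0)=0$ and $\dot r=e\cdot\gb$. By Step 1 and the monotonicity of $\partial\Hb$, we have $\operatorname{sign}(r)\,\ddot r\geq c_0$ a.e. on $\{r\neq0\}$.

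Hence $\{r=0\}$ is an interval $[0,s_0]$, and $|e\cdot x|=|\dot r(t)|\geq c_0(t-s_0)$. On $[0,s_0]$ we have $p(s)=p$ and $e\cdot\dot{\gb}=0$. It follows that $w(x,t)\geq c\,(t-|e\cdot x|/c_0)$, which proves (iii).
\end{proof}

\section{Examples}\label{sec:ex}

Let $d_p^*(y,y')=d_p(y,y')+d_p(y',y)$. Two phases belong to the same \emph{static class} if their base points satisfy $d_p^*(y,y')=0$. We first describe when $K$ vanishes.

\begin{proposition}\label{prop:zero}
If $v$ is a convex combination of velocities of phases from one static class, then $K(p,v,Q)=0$. In particular, this holds when $\Hb$ is differentiable at $p$. If $Q>0$, the condition is also necessary.
\end{proposition}

\begin{proof}
A cycle within one class has $\Sigma=0$, and its duration can be taken arbitrarily small. This proves sufficiency.

Suppose that $Q>0$ and $K=0$. Subtracting $\chi_p(y')-\chi_p(y)$ from $d_p(y,y')$ makes the cost of every switch nonnegative and does not change $\Sigma$. So nearly optimal cycles, extended periodically, contain stretches whose durations tend to infinity and whose total costs tend to zero. On these stretches $z\to0$ uniformly.

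By compactness of $\T^n$, two of the phases that are active at integer times in a stretch have base points at a distance tending to zero. Between these two times we get an itinerary with $\Sigma\to0$ and mean velocity tending to $v$. Any two of its base points satisfy $d_p^*\leq\Sigma$.

By Carath\'eodory's theorem, $v\in\conv\{\omega_0,\dots,\omega_n\}$, where each $(y_i,\omega_i)$ is a limit of phases and $d_p^*(y_i,y_j)=0$. Apply Lemma \ref{lem:phase}(b) to long initial arcs of the corresponding static rays. Since $d_p^*$ vanishes along a static ray, each $\omega_i$ is a convex combination of velocities of phases whose base points $y$ satisfy $d_p^*(y,y_i)=0$.
\end{proof}

With two phases, the second cell problem can be solved exactly.

\begin{proposition}\label{prop:two}
Suppose that the phases at $p$ form two static classes, with velocities $\omega_1\neq\omega_2$ respectively, at $d_p^*$-distance $b$. If $v=\theta\omega_1+(1-\theta)\omega_2$ with $0<\theta<1$, then
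\[
K(p,v,Q)=\Big(\frac9{32}\Big)^{1/3}\Big(b\,\theta(1-\theta)\,|\omega_1-\omega_2|_Q\Big)^{2/3}.
\]
\end{proposition}

\begin{proof}
Take a cycle of duration $T$, and merge cyclically adjacent legs of the same class. If $N$ legs of each class remain, then $\Sigma=Nb$. A leg of length $t_i$ contributes at least $|\omega_i-v|_Q^2t_i^3/24$ to the potential term. The legs of the two classes have total lengths $\theta T$ and $(1-\theta)T$. By Jensen's inequality,
\[
\frac\cC T\geq\frac b{T'}+\frac{aT'^2}{24},\qquad\text{where }T'=\frac TN,\quad a=\theta^2(1-\theta)^2|\omega_1-\omega_2|_Q^2.
\]
Equality holds for a centered sawtooth of period $T'$. The infimum over $T'$ is $(9ab^2/32)^{1/3}$.
\end{proof}

The last example is a charged particle in a periodic magnetic field in the plane. All the data are real analytic.

\begin{proposition}
Let $n=2$, $V(x)=\frac12|x|^2$, $g\equiv0$, and
\[
H(y,p)=\tfrac12(p_1+\cos2\pi y_2)^2+\tfrac12p_2^2-\tfrac12.
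\]
Then for every $t>0$ we have $u(0,t)=0$ and
\[
u^\e(0,t)=\Big(\frac9{32\pi^2}\Big)^{1/3}t\,\e^{2/3}+o(\e^{2/3}).
\]
\end{proposition}

\begin{proof}
The Lagrangian is
\[
L(y,v)=\tfrac12(v_1-\cos2\pi y_2)^2+\tfrac12v_2^2+\tfrac12\sin^22\pi y_2\geq|v_2\sin2\pi y_2|.
\]
The only curves of zero action run along $\{y_2=0\}$ with velocity $(1,0)$, or along $\{y_2=\frac12\}$ with velocity $(-1,0)$. So $\Hb(0)=0$, and these two circles are the static classes at $p=0$.

The Ma\~n\'e potential from either circle to the other is $\int_0^{1/2}\sin2\pi r\,dr=1/\pi$. Indeed, this is a lower bound by the inequality above. It is approached by curves with $v_1=\cos2\pi y_2$ and $|v_2|=|\sin2\pi y_2|$, completed by short segments and by free motion along the circles. Thus $b=2/\pi$.

Since $\Lb\geq0=\Lb(0)$, the only minimizer for $u(0,t)$ is $\gb\equiv0$, and its momentum is $0$. Apply Theorem \ref{thm:1}(ii) and Proposition \ref{prop:two} with $\theta=\frac12$ and $Q=\mathrm{Id}$.
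\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:phase}]
(a) A static ray satisfies $A_p(\xi|_{[0,T]})=-d_p(\xi(T),y)\leq\chi_p(\xi(T))-\chi_p(y)$. So equality holds a.e. in \eqref{eq:sub}. The left side of \eqref{eq:sub} is at most $C|\dot\xi|$ and the right side grows quadratically, which bounds the speed. Next,
\[
d_p(y,\xi(T))+A_p(\xi|_{[T,T']})+d_p(\xi(T'),y)\leq A_p(\xi|_{[0,T']})+d_p(\xi(T'),y)=0.
\]
The stated inequality follows from this and the triangle inequality.

(b) Extend $\xi_k$ as a constant after $T_k$. Let $\mathbb P_k$ be the law, in $C([0,\infty);\T^n)$, of $\xi_k(s+\cdot)$ with $s$ uniformly distributed in $[0,T_k]$. Increments of curves in $\T^n$ are computed on a lift. The functional
\[
\hat A_T(\xi)=A_p(\xi|_{[0,T]})-\chi_p(\xi(T))+\chi_p(\xi(0))
\]
is nonnegative and lower semicontinuous, and $\int_0^T|\dot\xi|^2\leq C(\hat A_T+T+1)$. Its $\mathbb P_k$-expectation is at most $T(A_p(\xi_k)+C+CT)/T_k$, which tends to $0$.

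Hence $(\mathbb P_k)$ is tight. A subsequence converges to a shift invariant measure $\mathbb P$ under which, almost surely, $\hat A_T=0$ for all $T$. The increment $\xi(1)-\xi(0)$ is bounded in $L^2(\mathbb P_k)$, and its mean tends to $\omega$. So its $\mathbb P$-mean is $\omega$. By Birkhoff's theorem, almost every $\xi$ has an asymptotic velocity $\omega(\xi)$, and the mean of $\omega(\xi)$ is $\omega$.

By Poincar\'e's recurrence theorem, almost every $\xi$ satisfies $\xi(T'_j)\to\xi(0)$ in $\T^n$ for some $T_j'\to\infty$. For every $T$ we then have
\[
d_p(\xi(T),\xi(0))\leq\lim_jA_p(\xi|_{[T,T'_j]})=\chi_p(\xi(0))-\chi_p(\xi(T))=-A_p(\xi|_{[0,T]}).
\]
The reverse inequality always holds, so $\xi$ is a static ray and $(\xi(0),\omega(\xi))$ is a phase.

Almost surely, $\xi(0)$ lies in the support of its law, and is therefore a limit of points on the curves $\xi_k$. Carath\'eodory's theorem selects $n+1$ such phases. After relabelling them and passing to a subsequence, the corresponding times are ordered.

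(c) Let $(y,\omega)$ be a phase with ray $\xi$. On $[0,T]$ the action $A_p$ is bounded, and for every $q\in\R^n$,
\[
-C\leq A_q=A_p+(p-q)\cdot(\xi(T)-\xi(0))+T(\Hb(q)-\Hb(p)).
\]
Dividing by $T$ and letting $T\to\infty$ gives $\omega\in\partial\Hb(p)$. Conversely, let $v\in\partial\Hb(p)$. Then $\Lb(v)-p\cdot v+\Hb(p)=0$, so optimal curves from $0$ to $Tv$ in time $T$ have $A_p=o(T)$. Now apply (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:close}]
In this proof, constants depend only on $H,p,v,Q$. Let $F$ be the face of $\partial\Hb(p)$ that contains $v$ in its relative interior, and let $E$ be the linear span of $F-v$. By hypothesis, $v$ is a convex combination, with positive weights, of all the velocities in the given itineraries. So these velocities lie in $F$.

Replace $z_j(0)$ by a nearest point of $E$ for the seminorm $|\cdot|_Q$. This does not increase the cost, so we may assume that each $z_j$ takes values in $E$. Let $\pi$ be the orthogonal projection of $E$ onto $E_0=E\cap\ker Q$. Then $|a-\pi a|\leq C|a|_Q$ for $a\in E$.

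\medskip
\emph{Steering.} Let $a,b\in E$ and $T\geq1+C|b-a|$. Then $v+(b-a)/T\in F$. By Lemma \ref{lem:phase}(c), this vector is a mixture of $n+1$ phases. Run through them $\lceil T\rceil$ times, in the right proportions. This gives an itinerary of duration $T$ from $a$ to $b$ that stays within $C$ of the segment $[a,b]$. Its cost is at most $CT(1+|a|_Q^2+|b|_Q^2)$.

In particular, there is $C_2$ with the following property. For $\sigma\leq\sigma'$, we can steer from $\pi z_j(\sigma)$ to $\pi z_j(\sigma')$ in time at least $\sigma'-\sigma$, at cost at most $C_2(1+\sigma'-\sigma)$. We also note that concatenating itineraries adds at most $C$ per junction, and that restricting one to a subinterval does not increase $\Sigma$.

\medskip
\emph{Moving the endpoints into $E_0$.} Let $\sigma_1\leq\sigma_2$ be the first and last times at which $\frac12|z_j|_Q^2\leq C_2$. Steer from $\pi z_j(0)$ to $\pi z_j(\sigma_1)$, and then to $z_j(\sigma_1)$. Follow the given itinerary until $\sigma_2$. Then steer to $\pi z_j(\sigma_2)$, and finally to $\pi z_j(R)$. If there are no such times, steer directly from $\pi z_j(0)$ to $\pi z_j(R)$.

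The discarded parts cost at least $C_2$ per unit time, which pays for their replacements up to a constant. So the new itinerary has duration at least $R$ and cost at most $\cC_j+C$. Its endpoints lie in $E_0$, and its increment is $\pi(z_j(R)-z_j(0))$.

\medskip
\emph{Concatenation.} Translation by a vector of $E_0$ does not change the cost. For a large integer $M$, concatenate $\lfloor\theta_jM\rfloor$ translates of the $j$-th new itinerary, for all $j$. The total increment lies in $E_0$ and is bounded independently of $M$. So one more steering, of bounded cost, produces a cycle. Its duration is at least $MR-O(1)$, and its cost is at most $M\sum_j\theta_j(\cC_j+C)+O(1)$. Letting $M\to\infty$ proves the lemma.
\end{proof}

\end{document}
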